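\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cond}{\mathfrak{c}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ovl}{\overline}
\newcommand{\ph}{\varphi}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GA}{GA}
\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Early rectification]{Early rectification for embeddings of affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
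\keywords{Embedding problem, rectifiable embeddings, polynomial automorphisms, local-global principle, polynomial rings}
\subjclass[2020]{14R10 (primary), 13B25 and 19B14 (secondary)}

\begin{document}

\begin{abstract}
We prove that over a field of characteristic zero every closed embedding of $\A^d$ into $\A^n$ can be made linear by an automorphism of $\A^n$, provided that $5n\ge 9d+7$. The classical bound is $n\ge 2d+2$. In particular, the embedding problem has a positive solution for $n=2d+1$ and all $d\ge 2$. The proof adapts the method of early stabilisation for unimodular columns over polynomial rings.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the embedding problem for affine spaces.

A closed embedding $f\colon\A^d\to\A^n$ over a field $k$ is called {\it rectifiable} if some polynomial automorphism of $\A^n$ transforms it into the standard embedding $x\mapsto(x,0)$. The {\it embedding problem}, which goes back to Abhyankar and Sathaye, asks whether in characteristic zero all closed embeddings are rectifiable. It is one of the basic problems on affine space, and it is tied to the cancellation and linearisation problems, see \cite{Kraft}, \cite{DuttaGupta}, \cite{Asanuma}.

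There are two classical positive results. For a line in a plane, rectifiability is the theorem of Abhyankar--Moh \cite{AbhyankarMoh} and Suzuki \cite{Suzuki}. For $n\ge 2d+2$ it is due to Craighero \cite{Craighero} and Jelonek \cite{Jelonek}. Kaliman \cite{Kaliman91}, and Nori and Srinivas \cite{Srinivas} proved more generally that in this range any two embeddings of a smooth affine variety of dimension $d$ differ by an automorphism.

As far as we know, no pair $(d,n)$ with $2\le d<n\le 2d+1$ has been settled positively. For $n=2d+1$ and $k=\mathbb{C}$, Kaliman \cite{Kaliman15} obtained a rectification by a holomorphic automorphism. The algebraic question stayed open already for planes in $\A^5$; see \cite{Das} for a discussion of this case. For $(d,n)=(1,3)$ and $k=\mathbb{R}$ the answer is negative, because the real points of an embedded line can form a trefoil \cite{Shastri}.

The bound $2d+2$ is the limit of general position: it is the condition for a general projection to $\A^{n-1}$ to remain an embedding. It plays the same role as the stable rank does for unimodular columns. Over polynomial rings, however, unimodular columns can be reduced far below the stable rank. This early stabilisation was discovered by Suslin \cite{Suslin77}, and made effective by Vaserstein \cite{Vaserstein} and, for the groups of types $E_6$ and $E_7$, by Gvozdevsky \cite{Gvozdevsky}. The scheme of the proof in \cite{Gvozdevsky} is as follows. First, one entry is made monic, which controls the column at infinity. This control yields a reduction over each of several localisations $B_s$ of the coefficient ring. Finally, the local reductions are converted into global ones that shift a variable by a multiple of $s^m$, and the shifts are composed so as to eliminate the variable.

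In the present paper we apply this scheme to embeddings. Our main result is the following theorem.

\begin{thm}\label{main}
Let $k$ be a field of characteristic zero, and let $d$ and $n$ be positive integers such that
$$
5n\ge 9d+7.
$$
Then every closed embedding $\A^d_k\to\A^n_k$ is rectifiable.

In other words, for any $f_1,\ldots,f_n$ that generate the $k$-algebra $k[x_1,\ldots,x_d]$ there is a polynomial automorphism $\ph$ of $\A^n_k$ such that
$$
\ph(f_1,\ldots,f_n)=(x_1,\ldots,x_d,0,\ldots,0).
$$
\end{thm}

Thus the embedding problem is solved for $n=2d+1$ and all $d\ge 2$. By the example of the trefoil, the value $d=1$ cannot be included for all fields. The problem is also solved for $n=2d$ and $d\ge 7$, and in general for $n=2d-r$ and $d\ge 5r+7$. The theorem says nothing about the remaining pairs, such as lines in $\mathbb{C}^3$ or hypersurfaces, and we do not claim that $\ph$ is tame.

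An embedding over a field has no coefficient ring to localise, so we have to create one. We show that several coordinates of $\A^n$ can be made to restrict to coordinates of $\A^d$. The embedding then becomes a family of embeddings over a polynomial ring, and its fibres lie in the classical range. This does not yet give a rectification near a fibre, since double points of a projection can escape to infinity. So we choose the coordinates in such a way that the secant directions are under control at infinity. This replaces the monic entry, and it is the main new step (Proposition~\ref{Base}).

The other steps are versions of known arguments. The local rectification is a relative form of the exchange of coordinates used in \cite{Kaliman91} and \cite{Srinivas}. The patching comes from \cite{Quillen} and \cite{Suslin77}, and we follow Section~7 of \cite{Gvozdevsky}. Its use for polynomial automorphisms, together with the homotopy $t^{-1}\ph(tT)$, goes back to Bass, Connell and Wright \cite{BCW}. The double point scheme is classical, see \cite{Kleiman}.

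The paper is arranged as follows. Section~\ref{Preliminaries} fixes the notation and collects some facts on general position. In Section~\ref{Reduction} we split Theorem~\ref{main} into four propositions, which are proved in Sections~\ref{ConductorSection}, \ref{BaseSection}, \ref{LocalSection} and~\ref{PatchSection}.

\section{Preliminaries and notation}\label{Preliminaries}

\subsection*{Generating columns}

All rings are commutative with unity. Throughout, $k$ is a field of characteristic zero, and $\ovl{k}$ is its algebraic closure. We write columns horizontally.

Let $B$ be a ring and $A=B[y_1,\ldots,y_e]$. For a column $u\in A^N$ we denote by $B[u]$ the $B$-subalgebra generated by its entries. We say that $u$ is {\it generating over $B$} if $B[u]=A$. Generating columns are the same thing as closed embeddings $\A^e_B\to\A^N_B$ over $B$.

By $\GA_N(B)$ we denote the group of polynomial automorphisms of $\A^N_B$ over $B$. It acts on $A^N$ by substitution, $u\mapsto\ph(u)$, and columns in the same orbit are called {\it equivalent over $B$}. For example, we may add to some of the entries arbitrary polynomials in the remaining entries.

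A column is {\it rectifiable over $B$} if it is equivalent to $(y_1,\ldots,y_e,0,\ldots,0)$. This does not depend on the choice of the variables $y_1,\ldots,y_e$ in $A$, since an automorphism of $\A^e_B$ extends to $\A^e_B\times\A^{N-e}$.

\subsection*{General position}

Points and tangent vectors of schemes of finite type over $k$ are taken over $\ovl{k}$. A set of negative dimension is empty. A property holds for a {\it general} matrix if it holds on a dense open subset of the space of matrices. Since $k$ is infinite, finitely many such properties can be satisfied at once by a matrix with entries in~$k$.

\begin{lem}\label{Incidence}
Let $Z$ be a scheme of finite type over $k$, let $V$ be an affine space, and let $E\sub Z\times V$ be a closed subset. Suppose that for every point $z\in Z$ the set $\{v\colon (z,v)\in E\}$ is empty or has codimension at least $c$ in $V$. Then for general $v$ the set $\{z\colon(z,v)\in E\}$ has dimension at most $\dim Z-c$.
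\end{lem}

\begin{proof}
We have $\dim E\le\dim Z+\dim V-c$. It remains to apply the theorem on the dimension of fibres to $E\to V$.
\end{proof}

The following facts are standard; the first one is a form of Noether normalisation.

\begin{lem}\label{Standard}
Let $X$ be an affine scheme of finite type over $k$.
\begin{enumerate}
\item If $\lambda\colon X\to\A^M$ is finite and $r\ge\dim X$, then $\ell\circ\lambda$ is finite for a general linear map $\ell\colon\A^M\to\A^r$.
\item A finite morphism from $X$ to a scheme of finite type over $k$ is a closed embedding if it is injective on points and on tangent spaces.
\end{enumerate}
\end{lem}

\begin{lem}\label{Projection}
Let $Y\sub\A^d$ be a closed subscheme all of whose Zariski tangent spaces have dimension at most $m$. If $e\ge 2m+1$, then a general linear map $\A^d\to\A^e$ restricts to a closed embedding of $Y$.
\end{lem}

\begin{proof}
We have $\dim Y\le m$, so the restriction is finite. Pairs of distinct points of $Y$ form a set of dimension at most $2m$, and tangent directions to $Y$ form a set of dimension at most $2m-1$. To identify a given pair, or to kill a given direction, is $e$ independent linear conditions on the map. We conclude by Lemmas~\ref{Incidence} and~\ref{Standard}.
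\end{proof}

We regard $\A^M$ as the subset $T_0\ne 0$ of the space $\P^M$ with coordinates $T_0,\ldots,T_M$. The hyperplane at infinity $T_0=0$ is identified with $\P^{M-1}$.

\begin{lem}\label{Boundary}
Let $X$ be a dense open subscheme of a separated $B$-scheme $\ovl{X}$. Let $\ovl{\lambda}\colon\ovl{X}\to\P^M_B$ be a $B$-morphism that restricts to a finite morphism $X\to\A^M_B$. Then $\ovl{\lambda}$ maps $\ovl{X}\sm X$ to the hyperplane at infinity.
\end{lem}

\begin{proof}
The inclusion of $X$ into $\ovl{\lambda}^{\,-1}(\A^M_B)$ is proper and has dense image, so it is onto.
\end{proof}

\subsection*{Double points and secant directions}

Let $H_e$ be the blow-up of $\A^e\times\A^e$ along the diagonal. It is a smooth irreducible variety of dimension $2e$. It is also the universal subscheme over the Hilbert scheme of two points of $\A^e$. Thus a morphism $S\to H_e$ is the same as a closed subscheme $\mathcal{T}\sub\A^e\times S$, finite and locally free of degree $2$ over $S$, together with a section $S\to\mathcal{T}$.

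The quotients $\mathcal{O}_{\mathcal{T}}/\mathcal{O}_S$ define a line bundle $\mathcal{L}$ on $H_e$. An element $a\in B[y_1,\ldots,y_e]$ gives a section $\partial a$ of $\mathcal{L}$ over $\Spec B\times H_e$, and $\partial$ is $B$-linear. Up to a nonzero factor that does not depend on $a$, the value of $\partial a$ at a pair of distinct points $p,q$ is $a(p)-a(q)$. Its value at a tangent direction is the derivative of $a$ in this direction.

If $u$ is a generating column of length $N$, then $\partial u$ vanishes nowhere. So it defines a morphism $[\partial u]\colon\Spec B\times H_e\to\P^{N-1}$. In particular, we have a morphism $[\partial y]$ to $\P^{e-1}$.

\begin{defn}
Let $B$ be a finitely generated $k$-domain, let $e\ge 1$, and let $u\in B[y_1,\ldots,y_e]^N$ be generating over $B$. We denote by $\Sigma(u)$ the closure of the image of the morphism
$$
(\mathrm{pr},[\partial u],[\partial y])\colon\Spec B\times H_e\to\Spec B\times\P^{N-1}\times\P^{e-1}.
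$$
Its fibre over a maximal ideal $\m$ of $B$ is denoted by $\Sigma(u)_\m$.
\end{defn}

The fibres of $\Spec B\times H_e$ have dimension $2e$. Those of $\Sigma(u)$ may be larger, because the closure contains the limits of secants that go to infinity.

\section{Reduction of Theorem \ref{main} to Propositions \ref{Conductor}, \ref{Base}, \ref{Local} and \ref{Patch}}\label{Reduction}

Suppose that $5n\ge 9d+7$ and $n\le 2d+1$. Set
\begin{equation}\label{Numbers}
j=2d-n+2,\qquad e=d-j,\qquad N=n-j.
\end{equation}
Then $j\ge 1$, and the assumption of the theorem reads $d\ge 5j-3$. It follows that
\begin{equation}\label{Inequalities}
N=2e+2,\qquad 2d-N=2j-2,\qquad e\ge 4j-3,\qquad N\ge d+1,\qquad 2N>3d.
\end{equation}
Indeed, $N-d=d-2j+2\ge 3j-1$ and $2N-3d=d-4j+4\ge j+1$.

In the first two propositions $A=k[x_1,\ldots,x_d]$, and the numbers are as above.

\begin{prop}\label{Conductor}
Every generating column in $A^n$ is equivalent over $k$ to a column $(z,u)$, where $z\in A^j$ and $u\in A^N$, with the following properties:
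\begin{enumerate}
\item $A$ is a finite $k[u]$-module;
\item the conductor $\cond=\{a\in A\colon aA\sub k[u]\}$ defines a subscheme of $\A^d$ all of whose tangent spaces have dimension at most $2j-2$.
\end{enumerate}
\end{prop}

\begin{prop}\label{Base}
Let $(z,u)$ be a generating column with the properties listed in Proposition~\ref{Conductor}. Then $A$ has a system of variables $\xi_1,\ldots,\xi_j,y_1,\ldots,y_e$ such that
\begin{enumerate}
\item $\xi_i-z_i\in k[u]$ for all $i$, so that $u$ is generating over $B=k[\xi_1,\ldots,\xi_j]$;
\item $\dim\Sigma(u)_\m\le 2e$ for every maximal ideal $\m$ of $B$.
\end{enumerate}
\end{prop}

In the other two propositions $e\ge 1$ and $N$ are arbitrary.

\begin{prop}\label{Local}
Let $B$ be a finitely generated $k$-domain, and let $u\in B[y_1,\ldots,y_e]^N$ be generating over $B$, where $N\ge\dim B+e+1$. Let $\m$ be a maximal ideal of $B$ such that $\dim\Sigma(u)_\m\le N-2$. Then $u$ is rectifiable over $B_s$ for some $s\in B\sm\m$.
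\end{prop}

\begin{prop}\label{Patch}
Let $B$ be a polynomial ring over $k$ in finitely many variables, and let $u\in B[y_1,\ldots,y_e]^N$ be generating over $B$. Suppose that for every maximal ideal $\m$ of $B$ there is $s\in B\sm\m$ such that $u$ is rectifiable over $B_s$. Then $u$ is rectifiable over~$B$.
\end{prop}

Let us deduce Theorem~\ref{main} from these propositions. Let $f\in A^n$ be a generating column.

If $n\ge 2d+2$, then $\dim\Sigma(f)\le 2d\le n-2$. So Proposition~\ref{Local} with $B=k$ shows that $f$ is rectifiable. This is the classical case.

Let $n\le 2d+1$. By Propositions~\ref{Conductor} and~\ref{Base}, the column $f$ is equivalent over $k$ to $(z,u)$, and hence to $(\xi,u)$. By~\eqref{Inequalities}, we have $N\ge\dim B+e+1$ and $2e=N-2$. So Proposition~\ref{Local} applies to $u$ at every maximal ideal of $B=k[\xi]$. By Proposition~\ref{Patch}, some element of $\GA_N(B)$ takes $u$ to $(y,0)$.

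This element is an automorphism of $\A^j\times\A^N=\A^n$ that preserves the first $j$ coordinates, and it takes $(\xi,u)$ to $(\xi,y,0)$. Since $(\xi,y)$ is a system of variables of $A$, the column $f$ is rectifiable.

\section{Obtaining a small conductor}\label{ConductorSection}

Here we prove Proposition~\ref{Conductor}. Put $X=\Spec A=\A^d$.

Write the given column as $(z,u^0)$ with $z\in A^j$ and $u^0\in A^N$. Let $\nu$ be the column of all monomials of degrees $1$ and $2$ in $z_1,\ldots,z_j$. For a matrix $Q$ of the appropriate size with entries in $k$, set
$$
u=u^0+Q\nu.
$$
The column $(z,u)$ is equivalent to $(z,u^0)$; in particular, it is generating. We show that it has the required properties for general $Q$.

\smallskip

{\bf Step 1.} The morphism $u\colon X\to\A^N$ is finite.

\smallskip

The column $(u^0,\nu)$ defines a closed embedding of $X$. Up to an invertible matrix on the left, a general linear map from its target to $\A^N$ has the form $(1\mid Q)$. Since $N\ge d$, Lemma~\ref{Standard} applies.

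\smallskip

{\bf Step 2.} All fibres of $u$ have length at most $2$.

\smallskip

A fibre of length at least $3$ contains a subscheme of length $3$. The Hilbert scheme of subschemes $T\sub X$ of length $3$ has dimension $3d$.

Fix $T$, and suppose that $u$ is constant on $T$ for some $Q$. Since $(z,u)$ is generating, the algebra $\mathcal{O}(T)$ is generated by $z$. As it is three-dimensional, it is spanned by $1$ and the entries of $\nu$. Hence the linear map
$$
Q\mapsto Q\nu\in\bigl(\mathcal{O}(T)/\ovl{k}\bigr)^N
$$
is onto, and the matrices $Q$ for which $u$ is constant on $T$ form an affine subspace of codimension $2N$. Since $2N>3d$, the claim follows from Lemma~\ref{Incidence}.

\smallskip

{\bf Step 3.} The zero scheme $D\sub H_d$ of $\partial u$ is empty or smooth of dimension $2j-2$.

\smallskip

Consider the scheme $E$ of pairs $(\eta,Q)$ such that $\partial u^0+Q\,\partial\nu$ vanishes at $\eta\in H_d$. At such a pair $\partial\nu(\eta)\ne 0$, for otherwise both $\partial z$ and $\partial u^0$ would vanish at $\eta$. So $E$ is a bundle of affine subspaces of codimension $N$ over the open set $\{\partial\nu\ne 0\}$ of $H_d$. In particular, $E$ is smooth.

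Since $k$ has characteristic zero, the projection $(\eta,Q)\mapsto Q$ is smooth over a dense open subset of the space of matrices \cite[III, Corollary~10.7]{Hartshorne}. Therefore, for general $Q$ its fibre $D$ is empty or smooth of dimension $2d-N=2j-2$.

\smallskip

{\bf Step 4.} The tangent spaces of $Y=\Spec A/\cond$ have dimension at most $2j-2$.

\smallskip

Set $C=k[u]$. The conductor $\cond$ is an ideal of both $A$ and $C$, and it is the annihilator of the finite $C$-module $A/C$. By Step~2 and Nakayama's lemma, this module is locally cyclic. Hence it is an invertible $C/\cond$-module. The exact sequence
$$
0\to C/\cond\to A/\cond\to A/C\to 0
$$
shows that $Y$ is finite and locally free of degree $2$ over $Y'=\Spec C/\cond$.

Therefore, the subscheme $\mathcal{T}=Y\times_{Y'}Y\sub X\times Y$ with its diagonal section defines a morphism $i\colon Y\to H_d$. On $\mathcal{T}$ the entries of $u$ are pulled back from the second factor, so $i$ factors through $D$. The composition of $i$ with the projection $H_d\to X$ to the marked point is the inclusion $Y\sub X$. Hence $i$ is injective on tangent spaces, and the claim follows from Step~3.

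This proves Proposition~\ref{Conductor}.

\section{Choosing the base}\label{BaseSection}

Here we prove Proposition~\ref{Base}. We keep the notation $X=\Spec A$.

\smallskip

{\bf Step 1.} Find variables $s_1,\ldots,s_j,y_1,\ldots,y_e$ of $A$ such that $s_i-z_i\in\cond$ for all $i$, and
\begin{equation}\label{Sum}
k[y]+\cond=A.
\end{equation}

We have $e\ge 2(2j-2)+1$. By Lemma~\ref{Projection}, there are linearly independent linear forms $y_1,\ldots,y_e$ in $x_1,\ldots,x_d$ that satisfy~\eqref{Sum}. Complete them to a basis by linear forms $s_1,\ldots,s_j$. By~\eqref{Sum}, we have $z_i-s_i\in P_i+\cond$ for some $P_i\in k[y]$. Now replace $s_i$ by $s_i+P_i$.

\smallskip

{\bf Step 2.} Show that $k[y]$ is integral over $\Gamma=k[y]\cap k[u]$.

\smallskip

Since $A$ is finite over $k[u]$, each $y_i$ satisfies an equation
$$
y_i^r+c_1y_i^{r-1}+\ldots+c_r=0,\qquad c_a\in k[u].
$$
By~\eqref{Sum}, there are $c'_a\in k[y]$ with $c'_a-c_a\in\cond$. Since $\cond\sub k[u]$, we have $c'_a\in\Gamma$. Moreover,
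$$
y_i^r+c'_1y_i^{r-1}+\ldots+c'_r\in k[y]\cap\cond\sub\Gamma.
$$
This is an equation of integral dependence of $y_i$ over $\Gamma$.

Consequently, there are $\gamma_1,\ldots,\gamma_R\in\Gamma$ such that $k[y]$ is finite over $k[\gamma]$. Let $\lambda\in A^M$ be the column that consists of $s_1,\ldots,s_j$, followed by all the elements $\gamma_a$ and all the products $\gamma_a\gamma_{a'}$, squares included. The morphism $\lambda\colon X\to\A^M$ is finite.

For any $j\times M$ matrix over $k$ of the form $\ell=(1\mid L)$, the column
$$
\xi=\ell\lambda
$$
differs from $s$ by elements of $\Gamma$. As $\Gamma\sub k[y]$, the elements $\xi,y$ form a system of variables of $A$. As $\Gamma\sub k[u]$, we have $\xi_i-z_i\in k[u]$. So the first assertion of the proposition holds for every $L$, and it remains to secure the second one.

\smallskip

{\bf Step 3.} Choose the matrix $\ell$.

\smallskip

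We introduce two projective varieties that do not depend on $\ell$. Let $\Pi\sub\P^M$ be the hyperplane at infinity. The rows of $\ell$ are linear forms on $\Pi$.

The morphism $(\lambda,u,y)$ embeds $X$ into $\P^M\times\P^N\times\P^e$. Let $\ovl{X}$ be the closure of its image. The set $\ovl{X}\sm X$ has dimension at most $d-1$, and by Lemma~\ref{Boundary} the first projection $\ovl{\lambda}$ maps it to $\Pi$.

Next, let $W^\circ\sub X\times X$ be the open set of pairs $(p,q)$ such that
$$
\lambda(p)\ne\lambda(q),\qquad u(p)\ne u(q),\qquad y(p)\ne y(q).
$$
Let $\Gr$ be the Grassmannian of lines in $\P^M$, and let $\Lambda(p,q)$ be the line through $\lambda(p)$ and $\lambda(q)$. Denote by $W$ the closure of the image of the morphism
$$
W^\circ\to\Gr\times\P^{N-1}\times\P^{e-1},\qquad (p,q)\mapsto\bigl(\Lambda(p,q),\,[u(p)-u(q)],\,[y(p)-y(q)]\bigr).
$$
Then $\dim W\le 2d$.

For an arbitrary $j\times M$ matrix $\ell$, set
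\begin{align*}
F_1&=\{p\in\ovl{X}\sm X\colon \ell\text{ vanishes at }\ovl{\lambda}(p)\},\\
F_2&=\{(\Lambda,\alpha,\beta)\in W\colon \Lambda\sub\Pi\text{ and }\ell\text{ vanishes on }\Lambda\}.
\end{align*}
Vanishing at a point is $j$ independent linear conditions on $\ell$, and vanishing on a line is $2j$ such conditions. By Lemma~\ref{Incidence}, for general $\ell$ we have
\begin{equation}\label{Bounds}
\dim F_1\le d-1-j=e-1,\qquad \dim F_2\le 2d-2j=2e.
\end{equation}
The sets $F_1$ and $F_2$ depend only on the kernel of $\ell$. So we can fix a matrix $\ell=(1\mid L)$ over $k$ that satisfies~\eqref{Bounds}. Put $\xi=\ell\lambda$ and $B=k[\xi]$.

\smallskip

{\bf Step 4.} Estimate the fibres of $\Sigma(u)$.

\smallskip

For this we may extend the scalars to $\ovl{k}$. Fix $b\in\A^j=\Spec B$, and let $(b,\alpha,\beta)$ be a point of $\Sigma(u)$. We show that $(\alpha,\beta)$ lies in one of three sets of dimension at most $2e$.

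If $p\ne q$ and $\xi(p)=\xi(q)$, then $y(p)\ne y(q)$ and $u(p)\ne u(q)$, because $y$ and $u$ are generating over $B$. Further, $\lambda$ is finite and $e\ge 1$. Hence the pairs $(p,q)\in W^\circ$ with $\xi(p)=\xi(q)$ form a nonempty open subset of the irreducible variety $\Spec B\times H_e$. The image of this subset is dense in $\Sigma(u)$.

Therefore, the point $(b,\alpha,\beta)$ is a limit along a curve in this subset. That is, there is a point $(p,q)$ of $W^\circ$ with coordinates in $\ovl{k}((\tau))$ such that $\xi(p)=\xi(q)$ and, as $\tau\to 0$,
$$
\xi(p)\to b,\qquad [u(p)-u(q)]\to\alpha,\qquad [y(p)-y(q)]\to\beta.
$$
Call a column over $\ovl{k}((\tau))$ {\it bounded} if all its entries lie in $\ovl{k}[[\tau]]$. The column $\xi(p)$ is bounded, and $A$ is integral over each of the rings $B[y]$, $B[u]$ and $B[\gamma]$. So if $p$ is unbounded, then $y(p)$, $u(p)$, $\gamma(p)$ and $\lambda(p)$ are unbounded. The same holds for $q$.

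\smallskip

{\it Case 1: both $p$ and $q$ are bounded.} The blow-up $H_e\to\A^e\times\A^e$ is proper. So $(p,q)$ has a limit in $\Spec B\times H_e$, and this limit lies over $b$. Hence $(\alpha,\beta)$ belongs to the image of $\{b\}\times H_e$, which has dimension at most $2e$.

\smallskip

{\it Case 2: exactly one of $p$ and $q$ is unbounded.} By symmetry, let it be $p$, and let $p_0\in\ovl{X}\sm X$ be its limit. The column $\lambda(p)$ is unbounded, while $\ell\lambda(p)=\xi(p)$ is bounded. So $p_0\in F_1$.

Since $q$ is bounded, $\alpha$ and $\beta$ are the limits of $[u(p)]$ and $[y(p)]$. These are the second and the third components of $p_0$, which lie in the hyperplanes at infinity of $\P^N$ and $\P^e$. Hence $(\alpha,\beta)$ belongs to the image of $F_1$, which has dimension at most $e-1$.

\smallskip

{\it Case 3: both $p$ and $q$ are unbounded.} Let $\Lambda\in\Gr$ be the limit of $\Lambda(p,q)$, so that $(\Lambda,\alpha,\beta)\in W$. Choose indices $a$ and $a'$ such that $\gamma_a(p)$ and $\gamma_{a'}(q)$ have poles at $\tau=0$. Let $T_{(a)}$, $T_{(a')}$ and $T_{(aa')}$ be the homogeneous coordinates on $\P^M$ that correspond to the entries $\gamma_a$, $\gamma_{a'}$ and $\gamma_a\gamma_{a'}$ of $\lambda$. Consider the linear form
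$$
T_0-\frac{T_{(a)}}{\gamma_a(p)}-\frac{T_{(a')}}{\gamma_{a'}(q)}+\frac{T_{(aa')}}{\gamma_a(p)\gamma_{a'}(q)}.
$$
Its value at $(1:\lambda(x))$, for $x\in X$, equals
$$
\left(1-\frac{\gamma_a(x)}{\gamma_a(p)}\right)\left(1-\frac{\gamma_{a'}(x)}{\gamma_{a'}(q)}\right).
$$
This is zero for $x=p$ and for $x=q$, so the form vanishes on $\Lambda(p,q)$. As $\tau\to 0$, the form tends to $T_0$. Hence $\Lambda\sub\Pi$.

The $j$ linear forms $\ell(T_1,\ldots,T_M)-\xi(p)T_0$ also vanish on $\Lambda(p,q)$. Passing to the limit and using $T_0|_\Lambda=0$, we see that $\ell$ vanishes on $\Lambda$. Thus $(\alpha,\beta)$ belongs to the image of $F_2$, which has dimension at most $2e$.

\smallskip

This proves Proposition~\ref{Base}.

\section{Rectification near a fibre}\label{LocalSection}

Here we prove Proposition~\ref{Local}. Now $A=B[y_1,\ldots,y_e]$ and $X=\Spec A$.

Take a general $N\times N$ matrix $\sigma$ and a general $N\times e$ matrix $\sigma'$ over $k$, and put
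$$
v=\sigma u,\qquad v'=\sigma'y.
$$
The matrix $\sigma$ is invertible, and $\sigma'$ has rank $e$. So $v$ is equivalent to $u$, and $v'$ is rectifiable. For $1\le i\le N$ consider the column
$$
g^{(i)}=(v'_1,\ldots,v'_{i-1},v_{i+1},\ldots,v_N)
$$
of length $N-1$. It is given by $i-1$ rows of $\sigma'$ and $N-i$ rows of $\sigma$. We view these rows as linear forms on $\P^{e-1}$ and $\P^{N-1}$ respectively, and call them the {\it forms of} $g^{(i)}$. To vanish at a given point of $\P^{N-1}\times\P^{e-1}$ is $N-1$ independent linear conditions on these forms.

\smallskip

{\bf Step 1.} The ring $A$ is finite over $B[g^{(i)}]$.

\smallskip

Embed $X$ into $\Spec B\times\P^N\times\P^e$ by means of $u$ and $y$, and let $Z$ be the closure of the image. Both $u$ and $y$ are generating over $B$. So, by Lemma~\ref{Boundary},
$$
Z\sm X\sub\Spec B\times\P^{N-1}\times\P^{e-1}.
$$
We have $\dim(Z\sm X)\le\dim B+e-1\le N-2$. By Lemma~\ref{Incidence}, the forms of $g^{(i)}$ have no common zero on $Z\sm X$.

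Let $\mathcal{V}$ be a valuation ring of the fraction field of $A$ that contains $B[g^{(i)}]$. Since $Z$ is proper over $B$, the ring $\mathcal{V}$ has a centre on $Z$. Suppose that this centre lies in $Z\sm X$. Then one of the forms is nonzero at the centre, while the homogenising coordinates of $\P^N$ and $\P^e$ both vanish there. So the corresponding entry of $g^{(i)}$ does not belong to $\mathcal{V}$, a contradiction.

Hence the centre lies in $X$, that is, $A\sub\mathcal{V}$. It follows that $A$ is integral over $B[g^{(i)}]$, and therefore finite.

\smallskip

{\bf Step 2.} There is $s\in B\sm\m$ such that $B_s[g^{(i)}]=A_s$ for all $i$.

\smallskip

Let $\Sigma_i\sub\Sigma(u)$ be the set of common zeros of the forms of $g^{(i)}$. Since $\dim\Sigma(u)_\m\le N-2$, Lemma~\ref{Incidence} shows that $\Sigma_i$ does not meet the fibre over $\m$. The projection $\Sigma(u)\to\Spec B$ is proper, so the image of $\Sigma_i$ is closed. Choose $s\in B\sm\m$ that vanishes on the images of all the sets $\Sigma_i$.

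Then $\partial g^{(i)}$ has no zeros on $\Spec B_s\times H_e$. This means that the $B_s$-morphism
$$
g^{(i)}\colon\A^e_{B_s}\to\A^{N-1}_{B_s}
$$
is injective on points and on tangent spaces. It is finite by Step~1, so it is a closed embedding by Lemma~\ref{Standard}.

\smallskip

{\bf Step 3.} Exchange the entries one at a time.

\smallskip

The columns
$$
(v'_1,\ldots,v'_{i-1},v_i,v_{i+1},\ldots,v_N)\quad\text{and}\quad(v'_1,\ldots,v'_{i-1},v'_i,v_{i+1},\ldots,v_N)
$$
differ only in the $i$-th entry. By Step~2, the difference $v'_i-v_i$ is a polynomial over $B_s$ in the other entries. So these columns are equivalent over $B_s$. Taking $i=1,\ldots,N$, we see that $v$ is equivalent to $v'$ over $B_s$.

This proves Proposition~\ref{Local}.

\section{Eliminating the parameter}\label{PatchSection}

Here we prove Proposition~\ref{Patch}. After a translation we may assume that $u(0)=0$. Introduce a parameter $t$, and set
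$$
u_t=t^{-1}u(ty)\in B[t][y_1,\ldots,y_e]^N.
$$
For $t=1$ this is $u$, and for $t=0$ it is the linear part of $u$. The next lemma is our counterpart of the shift of a variable in \cite[Section~7]{Gvozdevsky}.

\begin{lem}\label{Shift}
Let $s\in B$ be a nonzero element such that $u$ is rectifiable over $B_s$, and let $w$ be a new variable. Then for every sufficiently large $m$ the columns $u_t$ and $u_{t+s^mw}$ are equivalent over $B[t,w]$.
\end{lem}

\begin{proof}
Let $u=\ph(y,0)$, where $\ph\in\GA_N(B_s)$. Since $u(0)=0$, we have $\ph(0)=0$. Therefore,
$$
\ph_t(T)=t^{-1}\ph(tT)
$$
has coefficients in $B_s[t]$. It is an automorphism with the inverse $(\ph^{-1})_t$, and $u_t=\ph_t(y,0)$. Set
$$
\psi(t,w)=\ph_{t+w}\circ\ph_t^{-1}\in\GA_N(B_s[t,w]).
$$
This automorphism takes $u_t$ to $u_{t+w}$.

Both $\psi$ and $\psi^{-1}$ are congruent to the identity modulo $w$. Hence for large $m$ the substitution $w\mapsto s^mw$ clears the denominators in both of them. Since $B$ is a subring of $B_s$, we obtain an element $\psi(t,s^mw)\in\GA_N(B[t,w])$ that takes $u_t$ to $u_{t+s^mw}$.
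\end{proof}

By assumption, there are nonzero $s_1,\ldots,s_r\in B$ that generate the unit ideal and such that $u$ is rectifiable over each $B_{s_i}$. Take $m$ so large that Lemma~\ref{Shift} holds for all of them, and choose $w_1,\ldots,w_r\in B$ with
$$
s_1^mw_1+\ldots+s_r^mw_r=1.
$$
Put $t_0=0$ and $t_i=t_{i-1}+s_i^mw_i$, so that $t_r=1$. Apply Lemma~\ref{Shift} to $s_i$, and specialise $t\mapsto t_{i-1}$, $w\mapsto w_i$. We see that $u_{t_{i-1}}$ and $u_{t_i}$ are equivalent over $B$. Therefore, $u$ is equivalent over $B$ to its linear part $Jy$, where $J$ is an $N\times e$ matrix over $B$.

Since $u$ is generating, we have $y=G(u)$ for some column $G$ of polynomials over $B$. Differentiating at $y=0$, we see that $J$ has a left inverse, so its cokernel is projective. By the Quillen--Suslin theorem \cite{Quillen}, \cite{Suslin76}, finitely generated projective modules over a polynomial ring over a field are free. Hence $J$ can be completed to an invertible $N\times N$ matrix, and $Jy$ is rectifiable over $B$.

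This completes the proof of Proposition~\ref{Patch}, and with it the proof of Theorem~\ref{main}.

\begin{rem}
Characteristic zero is used only in Step~3 of Section~\ref{ConductorSection}; elsewhere it is enough that $k$ is infinite. The full strength of the inequality $5n\ge 9d+7$ is used only in Step~1 of Section~\ref{BaseSection}, where the subscheme defined by the conductor has to be embedded into $\A^e$.
\end{rem}

\end{document}
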